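\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\A{\mathbb A}
\def\OO{\mathcal O}\def\N{\mathcal N}\def\bG{\mathbf G}
\def\g{\mathfrak g}\def\p{\mathfrak p}\def\uu{\mathfrak u}\def\z{\mathfrak z}
\def\D{\mathfrak D}\def\fa{\mathfrak a}\def\fn{\mathfrak n}
\def\SU{{\rm SU}}\def\SL{{\rm SL}}\def\GL{{\rm GL}}
\def\vol{{\rm vol}}\def\val{{\rm val}}\def\Ad{{\rm Ad}}\def\tr{{\rm tr}}

\title{Sarnak's Density Conjecture for Arbitrary Congruence Subgroups of Cocompact Lattices in $\SU(n-1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sarnak's density conjecture predicts that, for a congruence subgroup $\Gamma$ of index $V$ in a cocompact arithmetic lattice, the representations whose matrix coefficients have integrability exponent at least $r$ occur with multiplicity $O(V^{2/r+\varepsilon})$. We prove the conjecture for $\SU(n-1,1)$, for every $n\ge3$, every cocompact arithmetic lattice and every congruence subgroup. The subgroup need not be normal, of a prescribed shape, or a product of local subgroups. It follows that the $i$th Betti number of any congruence cover of a compact arithmetic ball quotient of complex dimension $N>i$ is $O({\rm volume}^{i/N+\varepsilon})$. The proof counts cyclic matrices in the subgroup one characteristic polynomial at a time, and controls the weight of each polynomial through the invariant subspaces given by its divisors.
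\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma_1$ be a cocompact arithmetic lattice in a simple Lie group $G_\infty$. For an irreducible unitary representation $\pi$ of $G_\infty$, let $r(\pi)$ be the infimum of the $r\ge2$ for which the matrix coefficients of its Harish-Chandra module lie in $L^r$. For $\Gamma$ of finite index $V$ in $\Gamma_1$, let $m(\pi,\Gamma)$ be the multiplicity of $\pi$ in $L^2(\Gamma\backslash G_\infty)$. Sarnak and Xue \cite{SX} conjectured that
\begin{equation}\label{SXbound}
m(\pi,\Gamma)\ll V^{2/r(\pi)+\varepsilon}
\end{equation}
for principal congruence subgroups. They proved this for $\SL_2(\mathbb R)$ and $\SL_2(\mathbb C)$, and reached the weaker exponent $1-\frac56(1-2/r(\pi))$ for $\SU(2,1)$. \emph{Sarnak's density conjecture}, as formulated by Golubev and Kamber \cite[Conjecture 1.1]{GK}, asks for (\ref{SXbound}) for all congruence subgroups, with the multiplicities summed over any relatively compact set of representations.

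Density theorems have since been proved for particular families. These include families of lattices in products of copies of $\SL_2$ \cite{FHMM}, and subgroups of $\SL_n(\Z)$ of Hecke type \cite{Bl,KL}, Borel type \cite{As} and principal type \cite{AB,ABN}. For unitary groups, Marshall \cite{Ma} and Marshall and Shin \cite{MS} used endoscopy to treat cohomological representations at principal level, where their exponents are better than (\ref{SXbound}). Lutsko \cite{Lut} has recently deduced spherical density in any rank from a hypothesis on lattice point counts. For arbitrary congruence subgroups, the best bound we know of has exponent $1-\alpha(1-2/r(\pi))$ for some small $\alpha>0$ depending on $\Gamma_1$; see \cite{7s,FL} and \cite[Section 2.3]{GK}. We obtain $\alpha=1$ for complex hyperbolic lattices.

\begin{theorem}\label{main}
Let $n\ge3$, let $\Gamma_1$ be a cocompact arithmetic lattice in $\SU(n-1,1)$, let $\Omega$ be a relatively compact subset of the unitary dual, and let $\varepsilon>0$. There is a constant $C$ such that, for every congruence subgroup $\Gamma$ of $\Gamma_1$ and every $r>2$,
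$$\sum_{\pi\in\Omega,\ r(\pi)\ge r}m(\pi,\Gamma)\le C\,[\Gamma_1:\Gamma]^{2/r+\varepsilon}.$$
\end{theorem}

Lemma \ref{spectral} reduces the theorem to a lattice point count, which is proved in Theorem \ref{count}. The bound for Betti numbers is Corollary \ref{betti}. We do not treat other Lie groups here.

Our count resembles the way in which Brown, Praeger and Giudici \cite{BPG}, following Wall \cite{Wall}, count cyclic matrices in a subspace stabiliser over a finite field. A cyclic matrix is determined up to conjugacy by its characteristic polynomial $h$, and its invariant subspaces correspond to the divisors of $h$. The count is therefore a sum over $h$ of centraliser weights, and passing to the stabiliser only inserts a factor counting divisors. We write the number of lattice points as a sum of this kind in Section \ref{sum}. For a general subgroup the inserted factor has no formula. In Section \ref{local} we bound it by comparing the flags of invariant subspaces with a lattice of tangent vectors to the subgroup. The outcome is that the factor can be large only on sets of polynomials that have few integral points.

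Several ideas are borrowed. The variety of matrices with an invariant flag is the Grothendieck--Springer resolution, and our use of leading terms resembles Galligo's theorem on generic initial ideals. Lemma \ref{cover} is a $p$-adic form of Davenport's lemma \cite{Dav}. Lemma \ref{LP} adapts the dimension argument of Larsen and Pink \cite{LP}, in the limiting form of Hrushovski and Wagner \cite{HW}.

\section{Preliminary Results}

Put $\rho=n-1$. After passing to a subgroup of finite index, $\Gamma_1\subset G(F)$,where $F$ is totally real of degree $d$ and $G$ is the special unitary group of a central simple algebra of degree $n$, with an involution of the second kind, over a CM extension $E$ of $F$. The group $G$ is anisotropic, is $\SU(n-1,1)$ at one real place $v_0$, and is compact at the others. Let $\bG={\rm Res}_{F/\Q}G$, with Lie algebra $\g$ and with the integral structure given by an order of the algebra.

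Fix $\varepsilon>0$. Implied constants may depend on $\Gamma_1$, $\Omega$ and $\varepsilon$, except that those in exponents of $V$ depend only on $\Gamma_1$. Let $\OO$ be the valuation ring of $\overline\Q_p$, with $\val(p)=1$. Over $\overline\Q_p$ we have $\bG=\prod_\sigma\SL_n$, indexed by the $d$ embeddings $\sigma$ of $F$.

The primes below a sufficiently large constant are called \emph{bad}, and the others \emph{good}. At good primes $E$ is unramified and the splitting of $\bG$ is defined over an unramified extension of $\Z_p$. At bad primes, inclusions of lattices are understood up to a bounded power of $p$, and inequalities between valuations up to $O(1)$. This affects only implied constants. Let $K_0\le\prod_p\bG(\Z_p)$ consist of the elements congruent to $1$ modulo $p^2$ at each bad $p$.

For an $\OO$-lattice $L$ in a space with a volume form, $\vol(L)$ is the absolute value of the form on a basis, and $\ell(L)=-\log_p\vol(L)$. Indices are ratios of volumes. For $x=(x_1,\dots,x_M)$ put $p^x\OO^M=\bigoplus p^{x_i}\OO$ and $x(J)=\sum_{i\in J}x_i$. Define
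\begin{equation}\label{Ndef}
\N(L,x)=[L+p^x\OO^M:p^x\OO^M]=\max_J\ p^{x(J)}\max_{u_1,\dots,u_{|J|}\in L}|{\det}_J(u_1,\dots,u_{|J|})|,
\end{equation}
where $\det_J$ is the minor on the coordinates in $J$.

\subsection{Bounded Sets}

A set, variety or map over $\overline\Q_p$ is \emph{bounded} if it is defined by a formula of length $O(1)$ in the language of valued fields, with arbitrary parameters from an extension of $\Q_p$ of degree $O(1)$. We use three consequences of quantifier elimination for algebraically closed valued fields \cite{Rob,Holly}.
\begin{itemize}
\item The theory is model complete.
\item A bounded subset of the line is a Boolean combination of $O(1)$ balls.
\item The reduction of a bounded subset of $\OO^M$ is constructible, of bounded complexity.
\end{itemize}

\begin{lemma}\label{area}
Let $\mathcal Y\subset\A^M$ be a bounded variety and $Z\subset\mathcal Y\cap\OO^M$ a bounded set. Let $\phi$ be a bounded morphism from $\mathcal Y$ to a smooth bounded $\Q_p$-variety $Y$ of dimension $j$, with a $j$-form $\omega$. Suppose that $|\phi^*\omega(u_1,\dots,u_j)|\le\eta$ whenever the $u_i\in\OO^M$ are tangent to $\mathcal Y$ at a point of $Z$. Then $\phi(Z)\cap Y(\Q_p)$ has $|\omega|$-measure $O(\eta)$.
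\end{lemma}

\begin{proof}
By model completeness, a non-empty fibre of $Z$ over $y$ has a point algebraic over $y$ and the parameters, among which we include $p$. By compactness the equations for this point come from a finite list depending only on the formula. So we may assume that $\phi$ has finite fibres. After discarding a null set of $y$, it is \'etale over $y$.

The points over $Y(\Q_p)$ are defined over $O(1)$ extensions of bounded degree. Fix one, and expand the coordinates in an integral basis. This gives $O(1)$ algebraic functions $y_i$ of bounded degree, with values in $\Z_p$. On a basis of the integral tangent vectors some coordinate minor is a unit. Hence $|\omega|\le\eta\max_{|J|=j}|dy_J|$. By B\'ezout's theorem, $y_J$ is $O(1)$-to-one where $dy_J\ne0$. Thus $\int|dy_J|=O(1)$.
\end{proof}

For $C\subset\OO^M$, let $\mu_J(C)$ be the Haar measure of $\pi_J(C)\cap\Z_p^J$, where $\pi_J$ is the coordinate projection.

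\begin{lemma}\label{cover}
Let $C\subset\OO^M$ be bounded and $y\in\Z_{\ge0}^M$. The number of cosets $a+p^y\OO^M$, with $a\in\Z_p^M$, that meet $C$ is $\ll\sum_Jp^{y(J)}\mu_J(C)$.
\end{lemma}

\begin{proof}
In one variable, all but $O(1)$ of these balls are contained in $C$ or disjoint from it. By Fubini's theorem, thickening $C$ by $p^{y_i}\OO$ in coordinate $i$ increases the measure of its $\Z_p$-points by $O(p^{-y_i})$ times that of the projection omitting $i$. Thickenings and projections are bounded and commute with one another. Thicken each coordinate in turn, and divide by the measure of one coset.
\end{proof}

\subsection{Integers in a Box}

A \emph{box} is a product of intervals in $F\otimes\mathbb R$. By the product formula, a box of volume $X$ contains $O(1+X/N\fa)$ points of any coset of an ideal $\fa$.

\begin{lemma}\label{LP}
Let $p$ be good, let $\fn$ divide $p$ with $N\fn=p^f>1$, and let $\mathcal B$ be a box of volume $Y\cdot N\fa$, where $1\le Y\le p^f$. Let $W\subset(\fa/\fa\fn)\otimes\overline\F_p$ be a variety of bounded degree. Then the number of $a\in\fa\cap\mathcal B$ that reduce into $W$ is $\ll Y^{\dim W/f+\varepsilon}$.
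\end{lemma}

\begin{proof}
We use induction on $f$. Take a sequence of counterexamples, with boxes centred at $0$. Then $Y$ and $p$ tend to infinity. Consider the limit of $\log_Y$ of the count along an ultrafilter. Let $c_j$ be its supremum over all fixed dilates of the boxes and all sequences of varieties of bounded degree and dimension at most $j$. Then $c_0=0$, $c_f=1$, and by assumption $\kappa=\max_{j\ge1}c_j/j>1/f$. Let $j$ be largest with $c_j=\kappa j$, so that $j<f$. For a small $\eta>0$, choose irreducible varieties $W$ of dimension $j$ whose counts have exponent above $\kappa j-\eta$.

Let $u$ belong to a fixed $\Z$-basis of $O_F$, and put $j'=\dim(W+uW)$. Outside a proper closed subset of $W\times W$ of bounded degree, the map $(w,w')\mapsto w+uw'$ has fibres of dimension $2j-j'$. The closed subset contributes exponent at most $c_j+c_{j-1}$. Therefore
$$2\kappa j-2\eta\le\max\{c_{j'}+\kappa(2j-j'),\ \kappa(2j-1)\},$$
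which forces $j'=j$ when $\eta$ is small.

It follows that $W$ is invariant under translation by $u(w-w')$ for all $w,w'\in W$. Since $p$ exceeds the degree, it is invariant under the line spanned by this vector. Take $w,w'$ to be distinct rational points. The $O_F$-module generated by $w-w'$ contains a summand $\fa/\fa\p$, for some prime $\p$ dividing $\fn$. So $W$ is pulled back from the modulus $\fn/\p$, of norm $p^{f'}$ say, where $1\le f'<f$. By induction, after subdividing the box if $Y>p^{f'}$, its count is, for any $\varepsilon'>0$,
$$\ll Y^{1+\varepsilon'}\min(Y,p^{f'})^{-(f-j)/f'}\le Y^{j/f+\varepsilon'}.$$
This contradicts the choice of $W$.
\end{proof}

We identify $O_F\otimes\OO$ with $\OO^d$ using $\Z_p$-bases of the completions $O_v$. A \emph{radius} is a vector $x\in\mathbb R_{\ge0}^d$ that takes a constant value $x_v$ on the coordinates belonging to each place $v$. Write $|x|$ for the sum of its $d$ entries. It is important below that radii need not be integral.

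\begin{lemma}\label{box}
For each $p$ in a finite set $S$, let $x_p$ be a radius and $C_p\subset\OO^d$ a bounded set, with $\mu_J(C_p)\ll\N_p\,p^{-x_p(J)}$ for all $J$. Put $Q=\prod p^{|x_p|}$. In a box of volume $X\ge1$, the number of $a\in O_F$ that lie in every $C_p$ is
$$\ll O(1)^{|S|}X^\varepsilon\max(1,X/Q)\prod_p\N_p.$$
\end{lemma}

\begin{proof}
By subdividing the box or decreasing the radii, we may assume that $X=Q$ and that $x_p$ is integral at bad primes. Write $x=y+\delta$ with $y$ integral and $0\le\delta_v<1$. At a bad prime, Lemma \ref{cover} shows that $C_p$ meets $O(\N_p)$ rational cosets of $p^y\OO^d$.

Let $p$ be good. In each such coset, $C_p$ has a constructible reduction in $\overline\F_p^{\,d}$. Cut it into $O(1)$ irreducible pieces $W$ with the following property. If $r(T)$ is the dimension of the projection of $W$ to a set $T$ of places, then for $T\subset T'$ the map between the two projections has fibres of dimension at most $r(T')-r(T)$. Put
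$$\varphi(W)=\int_0^1r(\{v:\delta_v>u\})\,du.$$
Choosing coordinates greedily, in decreasing order of $\delta$, gives $\varphi(W)=\delta(J)$ for some $J$ on which $W$ projects dominantly.

That projection has $\gg p^{|J|}$ rational points. Apply Lemma \ref{cover} with $y$ increased by $1$ on $J$. The number of cosets with a piece dominating $J$ is then $\ll\N_p\max_{J'}p^{-\delta(J')-|J\setminus J'|}\le\N_p\,p^{-\delta(J)}$. Thus $\sum_Wp^{\varphi(W)}\ll\N_p$, the sum being over all cosets and pieces. So it suffices to fix a coset and a piece $W_p$ at each prime, and to bound the count by $O(1)^{|S|}X^\varepsilon\prod p^{\varphi(W_p)}$.

Give each $p$ a probability distribution on the chain of sets $T_p=\{v:\delta_v>u\}$. Minimise the mean of $\sum r(T_p)\log p$, subject to the mean of $\sum\log N(T_p)$ being $\sum|\delta_p|\log p$. Taking $u$ uniform shows that the minimum is at most $\sum\varphi(W_p)\log p$. There is only one constraint linking the primes. So some minimiser is deterministic at all primes but one, where it takes two values $T\subset T'$, with probabilities $1-\lambda$ and $\lambda$.

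Fix $a$ modulo the deterministic sets and $T$. There are $O(1)^{|S|}\prod p^{r(T_p)}$ choices. For each, Lemma \ref{LP}, with $\fn$ the product of the places in $T'\setminus T$ and $Y=(N\fn)^\lambda$, leaves $\ll X^\varepsilon p^{\lambda(r(T')-r(T))}$ values of $a$. Multiplying gives the bound.
\end{proof}

\subsection{Decomposition of a Congruence Subgroup}

We use three published results.
\begin{itemize}
\item An open subgroup of index $V$ in $K_0$ contains a principal congruence subgroup of level $\ll V^{O(1)}$ \cite{Lub}.
\item A finite subgroup $J$ of $\GL_N(\overline\F_p)$ has normal subgroups $J_3\le J_2\le J_1$ such that $[J:J_1]=O_N(1)$, $J_1/J_2$ is a product of simple groups of Lie type in characteristic $p$, $J_2/J_3$ is abelian of order prime to $p$, and $J_3$ is a $p$-group \cite[Theorem 0.2]{LP}.
\item A subgroup of $\GL_N(\F_p)$ generated by elements of order $p$ is a product of $O_N(1)$ subgroups of order $p$ \cite{HP}.
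\end{itemize}

\begin{lemma}\label{decomp}
An open subgroup of index $V$ in $K_0$ has a subgroup $K$ of index $\ll V^{O(\varepsilon)}$ with the following properties. It contains the principal congruence subgroup of a level $q=\prod_{p\in S}p^{k_p}\ll V^{O(1)}$, where $S$ includes the bad primes. For $p\in S$ there are a subgroup $H_p\le K\cap\bG(\Z_p)$ and a lattice $\Lambda_p$ between $p^{k_p}\g(\Z_p)$ and $\g(\Z_p)$. Some places over good primes in $S$ are called \emph{marked}. Moreover:

$(1)$ $\vol(\Lambda_p)\ll\vol(H_p)$.

$(2)$ There is a bounded polynomial map $w$ with $H_p\subset w(\Z_p^M)$. If $y,u\in\OO^M$, $w(y)\in\bG$ and $dw_y(u)$ is tangent to $\bG$, then $w(y)^{-1}dw_y(u)\in\Lambda_p\otimes\OO$.

$(3)$ For $\sigma$ over a marked place, the reductions of $K$ and $\Lambda_p$ at $\sigma$ preserve a common proper non-zero subspace of $\overline\F_p^{\,n}$.

$(4)$ The elements of $K$ with prescribed characteristic polynomials modulo all marked places lie in $\ll V^\varepsilon$ cosets of $H=\prod_{p\in S}H_p\prod_{p\notin S}\bG(\Z_p)$.
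\end{lemma}

\begin{proof}
Where $k_p>1/\varepsilon$, pass to the elements congruent to $1$ modulo $p^{\lceil\varepsilon k_p\rceil}$. For good $p\in S$, let $J$ be the image of the resulting group in $\bG(\F_p)$. Let $K$ be the subgroup mapping into $J_1$ at every such $p$. Since $\prod_{p\in S}O(k_p+1)^{O(1)}\ll V^\varepsilon$, the index is as claimed. Mark $v$ if $J_1$ is reducible at the embeddings over $v$.

Let $\psi$ be the list of determinants on the composition factors of $J_1$ at all $\sigma$. Each determinant is a product of eigenvalues, and is $1$ at an unmarked place. So the data in (4) leave $O(1)$ values of $\psi$ at each prime. The group $J_1/J_2$ is generated by elements of order $p>n$, so it fixes each weight space of $J_2$ in a composition factor. Hence $J_2$ acts on each factor by scalars. Consequently the subgroup $J^+$ generated by the $p$-elements of $J_1$ has bounded index in $\ker\psi$, and $(J^+\cap J_2)/J_3$ has bounded order.

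Let $K^+$ be the normal subgroup of elements mapping into every $J^+$. Let $P_p$ be its projection to $\bG(\Z_p)$, and let $N_p=K^+\cap\bG(\Z_p)$. The reduction of $P_p$ is normal in $J^+$. So, apart from factors of bounded total order, the composition factors of $P_p$ are cyclic of order $p$ or of Lie type in characteristic $p$. By Goursat's lemma, the composition factors of $P_p/N_p$ also occur at other primes. Thus $[P_p:N_p]$ is $O(1)$ for good $p$, and $O(1)^{|S|}$ for bad $p$. Let $H_p$ be generated by the pro-$p$ elements of $N_p$. Then $N_p/H_p$ has order prime to $p$, and so bounded order. This proves (4).

The reduction of $H_p$ is a product of $O(1)$ groups of order $p$. Its kernel is a product of $O(1)$ procyclic groups, because the quotients of its congruence filtration form an increasing chain of subspaces of $\g(\F_p)$. So $H_p$ is the image of $w_0(y)=\prod_j\exp(y_jX_j)$, where the $O(1)$ elements $X_j$ are logarithms of pro-$p$ elements of $H_p$. Modulo $p^{k_p}$, the series $w_0$ is a polynomial of bounded degree. Indeed, either $X_j\equiv0$ modulo $p^{\max(2,\varepsilon k_p)}$, or $p$ is good, $k_p\le1/\varepsilon$ and $X_j^n\equiv0$ modulo $p$.

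Let $w$ be this polynomial plus $p^{k_p}$ times a matrix of new variables. Let $\Lambda_p$ be spanned by $p^{k_p}\g(\Z_p)$ and the coefficients of the $w_0^{-1}\partial_jw_0$. Then (2) holds. At integer arguments $w_0^{-1}\partial_jw_0$ is an $H_p$-conjugate of $X_j$. By interpolation, $\Lambda_p$ lies in the span $\Lambda'$ of the logarithms of pro-$p$ elements of $H_p$. This gives (3).

Finally, choose a basis $Y_i$ of $\Lambda'$ among those logarithms. In coordinates on $\bG$ at the identity, $\prod\exp(y_iY_i)$ agrees modulo $p^{k_p}$ with a polynomial map of bounded degree whose Jacobian at $0$ has absolute value $\vol(\Lambda')$. The Jacobian is then $\gg\vol(\Lambda')$ on a set of measure $\gg1$, and the map is $O(1)$-to-one there. This gives (1).
\end{proof}

\subsection{Cyclic Matrices}

Let $f_X$ be the indicator of the ball of radius $\log X$ in $\SU(n-1,1)$. Distance is normalised so that $a_t={\rm diag}(e^t,1,\dots,1,e^{-t})$ has length $t$.

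\begin{lemma}\label{cyclic}
Let $1\ne\gamma\in G(F)$ be conjugate into $K_0$ at the finite places, and into the support of $f_X$ at $v_0$. Then its characteristic polynomial is $(x-1)^{n-m}h(x)$, where $2\le m\le n$, $h$ is squarefree and $h(1)\ne0$. The polynomial $h$ is determined by $m-1$ coordinates $t_i\in O_F$, each lying in a box of volume $O(X)$.
\end{lemma}

\begin{proof}
The eigenvalues are algebraic integers congruent to $1$ modulo $4$, so none is a non-trivial root of unity. By Kronecker's theorem, each irreducible factor of $h$ over $E$ has a root off the unit circle at some infinite place. This can happen only at $v_0$, where such eigenvalues are simple. So $h$ is squarefree.

The elementary symmetric functions $e_i$ of its roots satisfy $e_m=1$ and $\bar e_i=e_{m-i}$. They are $O(X)$ at $v_0$ and $O(1)$ at the other infinite places. Fix $0\ne\delta\in O_E$ with $\bar\delta=-\delta$. Take as coordinates $e_i+e_{m-i}$ for $1\le i\le m/2$, and $\delta(e_i-e_{m-i})$ for $1\le i<m/2$.
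\end{proof}

Since $G$ is anisotropic, $\gamma$ is semisimple. It is therefore the direct sum of an identity matrix and a cyclic matrix with polynomial $h$. In particular $h$ determines its geometric conjugacy class $\mathcal C_h$.

\section{The work of Sarnak and Xue}

We recall the passage from counting to multiplicities in \cite{SX}, and include the proof because we need uniformity over $\Omega$. For $K\le K_0$ open of index $V$, put
$$I(K,X)=\int_{G(F)\backslash G(\A)}\sum_{\gamma\in G(F)}(f_X\otimes1_K)(g^{-1}\gamma g)\,dg,$$
with Tamagawa measure. By strong approximation, this is comparable to the mean number of elements of $G(F)\cap K$ that move a point by at most $\log X$.

\begin{lemma}\label{spectral}
Suppose that $I(K,X)\ll V^{O(\varepsilon)}X^\rho$ whenever $1\le X^\rho\le V$. Then for $\Gamma=\Gamma_1\cap K$ the sum in Theorem \ref{main} is $\ll V^{2/r+O(\varepsilon)}$.
\end{lemma}

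\begin{proof}
We use standard facts from \cite[Chapters VII, VIII, XV and XVI]{Kn}. A non-tempered $\pi\in\Omega$ is the Langlands quotient of a principal series with parameters $(\xi,\nu)$. Here $\xi$ lies in a finite set, $0<\nu\le\rho$, and $2/r(\pi)=1-\nu/\rho$. The total multiplicity of $\Omega$ is $O(V)$, so we may assume that $1-2/r\ge\varepsilon$.

Fix $\xi$, and a minimal type $\tau$ of its principal series under the maximal compact subgroup $U$. It has multiplicity one and survives in $\pi$. Let $\Phi_\nu$ be the corresponding ${\rm End}(\tau)$-valued spherical function, and $P$ the projection of $\tau$ onto $\xi$. Langlands' limit formula gives $e^{(\rho-\nu)t}\Phi_\nu(a_t)\to c(\nu)P$, uniformly for $\varepsilon\rho\le\nu\le\rho$, with $c$ continuous and non-zero.

Define $T$ by $e^{2\rho T}=V$; we may assume that it is large. Put $\phi(ua_tu')=\overline{\tr(\tau(u)P\tau(u'))}$ for $u,u'\in U$ and $T-1\le t\le T$, and $\phi=0$ elsewhere. Then $\pi(\phi)$ has bounded rank, and Schur orthogonality gives $|\tr\,\pi(\phi)|\gg e^{(\rho+\nu)T}$. The usual bound by the Harish-Chandra function gives
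$$|\phi^**\phi|(ua_tu')\ll(1+t)e^{2\rho T-\rho t},$$
and this convolution vanishes for $t>2T$. By the trace formula and the hypothesis,
$$\sum_\pi m(\pi,\Gamma)\,e^{2(\rho+\nu)T}\ll V^{1+O(\varepsilon)}e^{2\rho T}.$$
Since $e^{2\nu T}\ge V^{1-2/r}$ when $r(\pi)\ge r$, the result follows.
\end{proof}

\section{Arbitrary Congruence Subgroups}

From now on $K$ is as in Lemma \ref{decomp}, $V=[K_0:K]$, and $1\le X^\rho\le V$.

\subsection{The Sum over Characteristic Polynomials}\label{sum}

Fix $m$ and put $s=m-1$. Let $\mathcal Z\subset\bG$ be the smooth variety of those $g$ for which each $g_\sigma$ has $m$ distinct eigenvalues other than $1$, and $g_\sigma-1$ has rank $m$. The coordinates of Lemma \ref{cyclic} give a map $t:\mathcal Z\to\A^{ds}$, whose fibres are conjugacy classes.

Order these eigenvalues as $\tau_1,\dots,\tau_m$ at each $\sigma$, and put $\tau_j=1$ for $j>m$. The corresponding chain of divisors of $h$ gives the invariant flag $\ker\prod_{j\le i}(g_\sigma-\tau_j)$, for $i\le m$. Let $\p\subset\g$ be its stabiliser and $\uu$ the nilradical of $\p$. Let $\z=\bigoplus\z_\sigma$ consist of the diagonal matrices, in a basis adapted to the flag, that have trace zero and vanish in the last $n-m$ positions. The roots of $\uu$ at $\sigma$ are the pairs $i<j$ with $i\le m$.

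A tangent vector $\delta g$ to $\mathcal Z$ moves the flag by some $\eta\in\g/\p$, and
\begin{equation}\label{tangent}
g^{-1}\delta g=(\Ad\, g^{-1}-1)\eta+y,\qquad y\in\z+\uu .
\end{equation}
The $\z$-component of $y$ is $\delta\log\tau$, and we also regard $dt$ as a map on $\z$. The tangent space of a class is an extension of $\g/\p$ by $\uu$. These two spaces are dual under the trace form, so the class has a volume form $\omega$, defined up to sign.

Let $D_h=\det(1-\Ad\,\gamma)$ on ${\rm Lie}\,G/{\rm Lie}\,G_\gamma$, where $\gamma\in\mathcal C_h$. Give $\mathcal C_h(F_v)$ the measure induced by the trace form on this quotient, multiplied by $|D_h|_v^{1/2}$. By the product formula these measures multiply to that of an $F$-rational invariant form. The eigenvalues are units, so (\ref{tangent}) shows that their product over $v\mid p$ is $|\omega|$. Let $\mu_h(K)$ be the measure of $K\cap\prod_{p\in S}\mathcal C_h(F\otimes\Q_p)$.

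\begin{lemma}\label{trace}
We have $I(K,X)\ll1+V^\varepsilon X^\rho\sum_h\mu_h(K)$, where $h$ runs over the polynomials of Lemma \ref{cyclic}.
\end{lemma}

\begin{proof}
Unfold the integral over the rational classes in $\mathcal C_h$. The centraliser $G_\gamma$ is connected and reductive, of bounded dimension. Its Tamagawa number is therefore $O(1)$, as is the number of rational classes in one adelic class \cite{San,Kot}. So $h$ contributes at most a constant times the integral of $f_X\otimes1_K$ over $\mathcal C_h(\A)$. Here the measure has convergence factors $L(1)\prod_vL_v(1)^{-1}$, where $L$ is the Artin $L$-function of the character group of $G_\gamma$. Up to a fixed factor, $L$ is a product of $L$-functions of non-trivial quadratic characters over fields of discriminant $\ll X^{O(1)}$. Hence $L(1)\ll V^\varepsilon$.

If $p\notin S$ is prime to $D_h$, the local integral at $v\mid p$ is
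$$|G(\F_v)|\,|G_\gamma(\F_v)|^{-1}(Nv)^{-\dim\mathcal C_h}=L_v(1)\bigl(1+O((Nv)^{-2})\bigr).$$
For the other $p\notin S$, apply Lemma \ref{area}, with the entries of $g$ and integral affine Pl\"ucker coordinates of the flags as coordinates. For integral tangent vectors both $\eta$ and $y$ in (\ref{tangent}) are integral, so the local integral is $O(1)$. As $|N D_h|\ll X^{O(1)}$, these factors and the omitted Euler factors have product $\ll V^\varepsilon$.

The compact places contribute $O(1)$. At $v_0$ there are $O(1)$ classes, each represented by $a_l$ times an element of the compact centraliser of the split torus. In Iwasawa coordinates, substitute $\gamma^{-1}u\gamma u^{-1}$ for the unipotent variable $u$. This bounds the local integral by a constant times $e^{\rho l}\int f_X(a_lu)\,du$. Averaging over a unit interval of $l$ bounds it in turn by the integral of $f_{eX}$ against the Harish-Chandra function. That integral is $\ll X^\rho\log(2X)$.
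\end{proof}

\subsection{The Local Weights}\label{local}

Fix $p\in S$, and write $\Lambda=\Lambda_p\otimes\OO$ and $\theta=s/\rho$. Let $\iota$ be the radius equal to $1$ at marked places and $0$ elsewhere.

\begin{definition}\label{Dg}
{\rm For $g\in\mathcal Z$, let $\D_g$ be the lattice of tangent vectors $\delta g$ with $g^{-1}\delta g\in\Lambda$ such that, for every ordering of the eigenvalues,
\begin{equation}\label{move}
[\eta,\Lambda\cap\uu]\subset\Lambda+\uu,\qquad[\eta,\Lambda\cap\p]\subset\Lambda+\p .
\end{equation}
Put $L_g=dt(\D_g)$ and $L_g^0=L_g\cap p^\iota\OO^{ds}$. For integral $g$ and marked $\sigma$, let $b_\sigma$ be one less than the number of distinct eigenvalues other than $1$ of the reduction of $g_\sigma$, or $0$ if there are none. Put $b(g)=\sum b_\sigma$.}
\end{definition}

Condition (\ref{move}) says that $\uu$ and $\p$ move with integral velocity in the Grassmannians of $\Lambda$. A radius is applied to $\OO^{ds}$ by using it in each of the $s$ factors.

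\begin{proposition}\label{localprop}
Let $g\in\mathcal Z(\Q_p)$ be the component at $p$ of an element of $K$, and let $b=b(g)$. There are numbers $A,B,\beta\ge0$ and a radius $x\ge\iota$, of size $O(k_p)$ and with bounded denominators, such that

$(1)$ $\vol_\omega(\D_g\cap\ker dt)\le p^{-A}$;

$(2)$ $\N(L_g,\iota)\le p^\beta$ and $\N(L_g^0,x)\le p^{s|x|+A-B-\beta}$;

$(3)$ $s|x|+b\le B+\beta$;

$(4)$ $\theta\,\ell(\Lambda)+(1-\theta)(b-\beta)\le B$.
\end{proposition}

\begin{proof}
Fix one ordering, and integral bases adapted to its flags, over an extension of bounded degree. Let $\mathfrak b=\mathfrak t+\fn$ be the upper triangular subalgebra. Let $\D\supset\D_g$ be defined by imposing (\ref{move}) for this ordering only, and let $D$ be its image in $\g/\p$. Put
$$A=\ell(\D\cap\ker dt),\qquad A_1=\ell(D)+\ell(\Lambda\cap\uu).$$
Then (1) holds.

Let $\Lambda_T\subset\mathfrak t$ be the lattice of diagonal parts of $\Lambda\cap\mathfrak b$, and put $M=\Lambda_T\cap\z$ and $M'=M+d\log\tau(\D)$. By (\ref{tangent}), the kernel of $\D\to D$ is $\Lambda\cap(\z+\uu)$. Its diagonal parts lie in $M$, and computing $\vol(\D)$ in two ways shows that they have index $p^{A-A_1}$ in $d\log\tau(\D)$. Hence
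\begin{equation}\label{index}
[M':M]\le p^{A-A_1},\qquad L_g\subset dt(M').
\end{equation}

\medskip\noindent\textbf{Leading terms.}
Order the roots of $\g$ by a generic dominant cocharacter that is larger on the roots of $\uu$ than on all other roots. This gives a filtration of $\g$ compatible with brackets, among whose steps are $\uu\subset\fn\subset\mathfrak b\subset\p$. The leading term of an element is its lowest non-zero term. Let the leading terms of $\Lambda$ in the root space of $\alpha$ form $p^{f_\alpha}\OO$. For $\alpha$ in $\uu$, let those of $D$ in the root space of $-\alpha$ form $p^{c_\alpha}\OO$, and put $a_\alpha=f_\alpha+c_\alpha$. Then
$$A_1=\sum_{\alpha\text{ in }\uu}a_\alpha,\qquad\ell(\Lambda)=\sum_\alpha f_\alpha+\ell(\Lambda_T).$$

Now work in one factor $\sigma$. Taking leading terms in the first part of (\ref{move}) gives, for $i\le m$,
\begin{equation}\label{coroot}
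p^{a_{ij}}(E_{ii}-E_{jj})\in\Lambda_T\quad(j>i),\qquad f_{jj'}+f_{j'j}\le a_{ij}+a_{ij'}\quad(j'>j>m).
\end{equation}
In particular $a_{ij}\ge0$. For $i\le m$, let $\mu_i$ be the least $a_\alpha$ over the roots of $\uu$ involving $i$. For $i>m$ put $\mu_i=\infty$. For each root $(i,j)$ of $\uu$ put
$$w_{ij}=\min\{\val(\tau_i-\tau_j),\mu_i,\mu_j\}.$$
By (\ref{tangent}), $(\Ad\,g^{-1}-1)D\subset\Lambda+\p$. By (\ref{move}), $[D,y]\subset\Lambda+\p$ for the elements $y\in\Lambda\cap\mathfrak b$ whose diagonal parts appear in (\ref{coroot}). Taking leading terms in both inclusions gives
\begin{equation}\label{lower}
f_{ij}+f_{ji}\le a_{ij}+w_{ij}.
\end{equation}

\medskip\noindent\textbf{Two inequalities.}
Put
$$w=\sum_{i<j\le m}w_{ij},\quad P=w+\sum_{i<j\le m}a_{ij},\quad w'=\sum_{i\le m<j}w_{ij},\quad R=\sum_{i\le m<j}a_{ij}.$$
Let $\lambda$ be least such that the pairs $i<j\le m$ with $a_{ij}\le\lambda$ connect $\{1,\dots,m\}$. Let $\Delta=\max_{i\le m}\sum_{j\le m,\,j\ne i}w_{ij}$, where $w_{ji}=w_{ij}$. We claim that
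\begin{equation}\label{two}
s(\lambda+\Delta)\le P,\qquad sw'\le(n-m)P .
\end{equation}

For $u\ge0$, partition the $i\le m$ with $\mu_i>u$ by the relation $\val(\tau_i-\tau_j)>u$. Let $c=c(u)$ be the size of a largest class, or $0$ if there is none. Write $P=\int_0^\infty P(u)\,du$, where $P(u)$ counts the terms $a_{ij}$ and $w_{ij}$ of $P$ that exceed $u$. Every pair meeting the class has $a_{ij}>u$, and every pair inside it has $w_{ij}>u$. So $P(u)\ge c(m-c)+2\binom c2=sc$. If $u<\lambda$, all pairs across some cut have $a_{ij}>u$, so $P(u)\ge s$. On the other hand,
$$\lambda+\Delta\le\int_0^\infty\max\{c(u),1_{u<\lambda}\}\,du,\qquad w'\le(n-m)\int_0^\infty c(u)\,du .$$
The second bound holds because the $i$ with $w_{ij}>u$ for some $j>m$ lie in one class. This proves (\ref{two}).

Put $T=P+w'+(n/m)R$. Since $sn/m\le\rho$, it follows from (\ref{two}) that
\begin{equation}\label{theta}
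\theta T\le P+R .
\end{equation}
Choose $i\le m$ with $\sum_{j>m}a_{ij}\le R/m$. By (\ref{coroot}), the roots with both indices above $m$ contribute at most $(n-m-1)R/m$ to $\sum f_\alpha$, and this factor contributes at most $R/m$ to $\ell(\Lambda_T)-\ell(M)$. By (\ref{lower}), the remaining roots contribute at most $P+w'+R$. Restoring the index $\sigma$, we obtain
\begin{equation}\label{volume}
\ell(\Lambda)\le\sum_\sigma T_\sigma+\ell(M).
\end{equation}

\medskip\noindent\textbf{Proof of (2).}
Define
$$B=\sum_\sigma(P_\sigma+R_\sigma)+\ell(M)=A_1+\sum_\sigma w_\sigma+\ell(M),\qquad p^\beta=\N(dt(M'),\iota).$$
For the moment use the coordinates $\sigma$ on $O_F\otimes\OO$, and put $x_\sigma=\max\{\lambda_\sigma+\Delta_\sigma,\iota_\sigma\}$. By (\ref{coroot}), $M$ contains $M_0=\bigoplus p^{\lambda_\sigma}\z_\sigma(\OO)$.

In one factor, use the basis $E_{ii}-E_{11}$ of $\z_\sigma$. A $k\times k$ minor of $dt$ is an integral polynomial in the $\tau_i$, alternating in $k+1$ of them. It is divisible by their Vandermonde determinant, so its valuation is at least $w-(s-k)\Delta$. As $x_\sigma-\lambda_\sigma\ge\Delta_\sigma$, formula (\ref{Ndef}) gives
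$$\log_p\N(dt(M_0),x)\le\sum_\sigma\bigl(s(x_\sigma-\lambda_\sigma)-w_\sigma\bigr).$$
Multiplying by $[M':M_0]$ and using (\ref{index}), we find $\N(dt(M'),x)\le p^{s|x|+A-B}$. For any lattice $L$ and $x\ge\iota$ we have $\N(L,x)=\N(L,\iota)\,\N(L\cap p^\iota\OO^{ds},x)$. This proves both bounds in (2).

The lattice $L_g^0$ is Galois invariant, and $\log\N(L_g^0,x)$ is convex in $x$ by (\ref{Ndef}). So we may average $x_\sigma$ over the embeddings belonging to each place. This makes $x$ a radius, and preserves both (2) and $|x|$.

\medskip\noindent\textbf{Proof of (3) and (4).}
For marked $\sigma$, let $\mathfrak P\subset\mathfrak{sl}_n(\OO)$ be the stabiliser modulo $p$ of the subspace in Lemma \ref{decomp}(3). It contains the projection of $\Lambda$, and $\ell(\mathfrak P)\ge\rho$. Define $M_\sigma\subset\z_\sigma$ from $\mathfrak P$ as $M$ was defined from $\Lambda$. The leading terms of $\mathfrak P$ include those of $\Lambda$ in this factor. So the proof of (\ref{volume}) gives $\rho\le T_\sigma+\ell(M_\sigma)$. By (\ref{theta}), $s\le P_\sigma+R_\sigma+\ell(M_\sigma)$. Together with (\ref{two}), this yields
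\begin{equation}\label{radius}
s|x|\le B-\ell(M)+\sum_{\sigma\text{ marked}}\ell(M_\sigma).
\end{equation}

The projectors belonging to the distinct eigenvalues of the reduction of $g_\sigma$ are integral polynomials in $g_\sigma$. They therefore preserve the flag, and preserve the marked subspace modulo $p$. Take the traceless combinations of those belonging to eigenvalues other than $1$. This gives $b_\sigma$ vectors in $M_\sigma$. Their images under $dt$ are independent over the residue field, because the partial fractions of the reduction of $h'/h$ are independent and $p>n$. Hence $M_\sigma\cap dt^{-1}(p\OO^s)$ has index at least $p^{b_\sigma}$ in $M_\sigma$. Since $M$ projects into each $M_\sigma$,
$$b+\sum_{\sigma\text{ marked}}\ell(M_\sigma)\le\ell\bigl(M\cap dt^{-1}(p^\iota\OO^{ds})\bigr)\le\ell(M)+\beta .$$
With (\ref{radius}) this proves (3). It also gives $b-\beta\le\ell(M)$. By (\ref{theta}) and (\ref{volume}), $\theta\ell(\Lambda)\le B-(1-\theta)\ell(M)$, and (4) follows.

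All the numbers chosen are $O(k_p)$ because $p^{k_p}\g(\OO)\subset\Lambda\subset\g(\OO)$. Their denominators are bounded because we worked over an extension of bounded degree.
\end{proof}

\subsection{The Lattice Point Count}

\begin{theorem}\label{count}
If $K$ is as in Lemma \ref{decomp} and $1\le X^\rho\le V$, then $I(K,X)\ll V^{O(\varepsilon)}X^\rho$.
\end{theorem}

\begin{proof}
By Lemma \ref{trace}, it suffices to fix $m$ and to show that $\sum_h\mu_h(K)\ll V^{O(\varepsilon)}$. In this proof we suppress factors $V^{O(\varepsilon)}$.

Let $L_{g,i}\subset\OO^d$ consist of the $t_i$-components of those vectors of $L_g^0$ whose earlier components vanish. Put $p^{\nu_i}=\N(L_{g,i},x)$. Then
\begin{equation}\label{nu}
\sum_{i=1}^s\nu_i\le\log_p\N(L_g^0,x)\le s|x|+A-B-\beta .
\end{equation}
Call a tuple $(A,B,\beta,b,x,\nu_1,\dots,\nu_s)$ obtained from Proposition \ref{localprop} in this way a \emph{type}. There are $O(k_p+1)^{O(1)}$ types at $p$, so we may fix one at each $p\in S$. Say that $g\in\mathcal Z\cap\bG(\OO)$ has this type if $b(g)=b$, $\vol_\omega(\D_g\cap\ker dt)\le p^{-A}$, $\N(L_g,\iota)\le p^\beta$, and $\N(L_{g,i},x)\le p^{\nu_i}$ for all $i$. These conditions define a bounded set.

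Fix a coset $g_0H$ in $K$. At $p$, let $Z$ be the set of tuples made up of:
\begin{itemize}
\item a point $y\in\OO^M$ for which $g=g_0w(y)$ has the chosen type;
\item the eigenvalues of $g$;
\item integral affine Pl\"ucker coordinates, relative to a basis of $\Lambda$, of all the subspaces $\uu$ and $\p$ attached to $g$.
\end{itemize}
We treat the $O(1)$ Pl\"ucker charts separately. The algebraic relations among these data define a bounded variety. By Lemma \ref{decomp}(2) and Definition \ref{Dg}, its integral tangent vectors at points of $Z$ give vectors in $\D_g$. There are three consequences.

(a) By Lemma \ref{area}, the elements of $g_0H_p$ of this type in any one class have measure $\ll p^{-A}$.

(b) By (\ref{Ndef}) and Lemmas \ref{area} and \ref{cover}, their coordinates $t$ take $\ll p^\beta$ values modulo $p^\iota$.

(c) Fix such a value $t^0$, and adjoin $p^{-\iota}(t-t^0)$ to the integral coordinates. Fix also $t_1,\dots,t_{i-1}$. Integral tangent vectors now have $dt_i\in L_{g,i}$. By (\ref{Ndef}) and Lemma \ref{area}, the set $C_p$ of values of $t_i$ satisfies $\mu_J(C_p)\ll p^{\nu_i-x(J)}$.

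Put $Q=\prod p^{|x|}$, and apply Lemma \ref{box} to $t_1,\dots,t_s$ in turn. By (a), (c) and (\ref{nu}), a fixed coset and a fixed system of residues $t^0$ contribute to $\sum_h\mu_h(K)$ at most
\begin{equation}\label{one}
\max(1,X/Q)^s\prod_pp^{\nu_1+\dots+\nu_s-A}\ll\max(Q,X)^s\prod_pp^{-B-\beta}.
\end{equation}

Let $N$ be the number of pairs of a coset and a system of residues that occur. By (b), $N\ll[K:H]\prod p^\beta$. The roots of $h$ have product $1$, so the residues at $p$ lie on a variety of dimension $b$ and bounded degree. Thus Lemma \ref{decomp}(4) gives a second bound, $N\ll\prod p^b$.

If $Q\ge X$, use the second bound. By Proposition \ref{localprop}(3), the sum of (\ref{one}) over all pairs is $\ll\prod p^{b+s|x|-B-\beta}\ll1$.

If $Q<X$, use the geometric mean of the two bounds, with weights $\theta$ and $1-\theta$. By Proposition \ref{localprop}(4) and Lemma \ref{decomp}(1), the sum is
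$$\ll X^s[K:H]^\theta\prod_pp^{(1-\theta)(b-\beta)-B}\ll X^s\Bigl([K:H]\prod_p\vol(\Lambda_p)\Bigr)^\theta\ll X^sV^{-\theta}\le1 .$$
This completes the proof.
\end{proof}

Theorem \ref{main} now follows. Multiplicities do not decrease on passing to a subgroup of finite index. By Lemma \ref{decomp}, any congruence subgroup has a subgroup $\Gamma_1\cap K$, of index $\ll V^{O(\varepsilon)}$ in it, to which Theorem \ref{count} and Lemma \ref{spectral} apply. By strong approximation $[\Gamma_1:\Gamma_1\cap K]\asymp[K_0:K]$. Finally we rescale $\varepsilon$.

\subsection{Betti Numbers}

\begin{corollary}\label{betti}
Let $\Gamma$ be a torsion-free congruence subgroup of $\Gamma_1$, and let $Y$ be the quotient by $\Gamma$ of the complex ball of dimension $n-1$. For $0\le i<n-1$,
$$\dim H^i(Y,\mathbb C)\ll\vol(Y)^{i/(n-1)+\varepsilon}.$$
\end{corollary}

\begin{proof}
By Matsushima's formula, the left side is a fixed linear combination of the multiplicities of finitely many representations. These satisfy $2/r(\pi)\le i/(n-1)$, by the classification in \cite[Chapter VI, Section 4]{BW}. Apply Theorem \ref{main}.
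\end{proof}

\end{document}
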